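\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,parskip,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\dif}{\,\mathrm{d}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Lower Tails of the KPZ Fixed Point]{Lower-Tail Large Deviations of the KPZ Fixed Point\\ and a Potential Mean Field Game}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the large deviations of the KPZ fixed point at the speed of its lower tail. For every upper semicontinuous initial condition that is bounded above, the space-time height profile satisfies a weak large deviation principle with rate function $\frac{4\sqrt3}{5\pi}\iint(-\partial_tu+\frac14|\partial_xu|^2)_+^{5/2}$. The probability of staying below a given ceiling, at any number of points and times, decays at a rate given by the value of a first order potential mean field game with coupling $(\pi^2m^2/12)^{1/3}$. The proof rests on the relaxation of a controlled Hamilton-Jacobi equation to a convex problem over subsolutions. The constant is identified by comparing an explicit solution of the game with the Tracy-Widom tail. As an application we compute the lower tail of the maximum of the Airy$_2$ process minus an arbitrary parabola.
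\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The KPZ fixed point, constructed by K.~Matetski, J.~Quastel and D.~Remenik \cite{MQR}, and the directed landscape $\LL$, constructed by D.~Dauvergne, J.~Ortmann and B.~Vir\'ag \cite{DOV}, are the conjectured universal limits of one dimensional random growth and of planar random metrics. Their large deviations have two speeds. Raising the height by $1/\e$ has a cost of order $\e^{-3/2}$, while lowering it by $1/\e$ has a cost of order $\e^{-3}$.

The first speed is well understood. J.~Quastel and L.-C.~Tsai treated it for TASEP \cite{QT}, and S.~Das, D.~Dauvergne and B.~Vir\'ag found the rate function for the directed landscape \cite{DDV}. That function is infinite on lower deviations. At the second speed, S.~Olla and L.-C.~Tsai proved sample path bounds for TASEP whose upper and lower rate functions differ \cite{OT}. J.~de Gier, R.~Kenyon and S.~Watson computed the surface tension of the related five-vertex model by the Bethe ansatz \cite{GKW}. In first passage percolation, R.~Basu, S.~Ganguly and A.~Sly \cite{BGS} and J.~Verges \cite{V} obtained rate functions at the corresponding speed, but not explicit ones. To our knowledge no sample path principle at this speed was known for the KPZ fixed point, and sharp lower-tail constants were limited to special cases with tractable exact formulas.

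In this article we prove such a principle. We study
\begin{equation}\label{eq:h}
h_\e(x,t)=\sup_{y\in\R}\big\{f(y)+\LL_\e(y,0;x,t)\big\},\qquad
\LL_\e(y,s;x,t)=\e\,\LL\big(y/\sqrt\e,s;x/\sqrt\e,t\big).
\end{equation}
By \cite{NQR}, this is the KPZ fixed point started from $\e^{-1}f(\sqrt\e\,\cdot)$, rescaled. We show that
\begin{equation}\label{eq:informal}
\PP(h_\e\approx u)\approx\exp\Big(-\frac{c_*}{\e^3}\iint\Big(-\partial_tu+\frac14|\partial_xu|^2\Big)_+^{5/2}\dif x\dif t\Big),
\qquad c_*=\frac{4\sqrt3}{5\pi}.
\end{equation}
The precise statement is Theorem \ref{thm:ldp}. Theorem \ref{thm:tail} gives the exponential rate of all multi-point and multi-time lower tails as the value of a convex problem. Away from the constraints, the formal optimality condition of that problem is the mean field game system
\begin{equation}\label{eq:mfg}
\left\{\begin{array}{cl}
(i)&-\partial_tu+\frac14|\partial_xu|^2=(\pi^2m^2/12)^{1/3},\\[0.3em]
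(ii)&\partial_tm-\frac12\partial_x(m\,\partial_xu)=0.
\end{array}\right.
\end{equation}

Here is a heuristic reading of these formulas. The height is the best weight of a path. To lower it, all competing paths must be penalized, say by a toll $\gamma(x,t)$ per unit time. Under KPZ scaling a toll behaves like $t^{-2/3}$ and an area like $t^{5/3}$, which forces a cost proportional to $\iint\gamma^{5/2}$. The competing paths are the agents of the game, and $m$ is their density.

Our method comes from the variational theory of mean field games, in the form used by P.~J.~Graber, A.~Mullenix and L.~Pfeiffer \cite{GMP}, which builds on \cite{BB,C,CGPT}. There a controlled Hamilton-Jacobi (HJ) equation is relaxed to an inequality. The relaxed problem is convex and is dual to the control of a continuity equation. We make the same relaxation on the level of events, replacing ``$h_\e$ is close to $u$'' by ``$\LL_\e(p;q)\le u(q)-u(p)$ for all $p,q$''. The probability of the relaxed event is log-concave in $u$. We may therefore mollify $u$ and reduce to affine functions, whose cost is fixed by symmetry up to one constant. An explicit solution of \eqref{eq:mfg} determines the constant.

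Several ingredients have precedents. The exponent $5/2$ appears in the Bethe ansatz computation of B.~Derrida and J.~Lebowitz for TASEP on a ring \cite{DL}, whose constant agrees with $c_*$ after a change of units. Controlled HJ equations, with quadratic cost, and their solutions with parabolic profile are familiar from the weak noise theory of the KPZ equation \cite{KK,MKV,LT}. Similar profiles occur in mean field games \cite{CMP}. Log-concavity was used for one-point lower tails in \cite{DLM}.

After fixing the notation and the results we quote, we introduce two optimization problems in duality and solve an example (Section \ref{sec:duality}). We then compute the cost of the relaxed event up to an unknown constant (Section \ref{sec:cost}). The constant and the lower tails are obtained next (Section \ref{sec:tails}), and the sample path principle last (Section \ref{sec:ldp}). We treat one initial condition at a time, and do not give a principle for the whole metric $\LL_\e$.

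\subsection{Notation}

Points of the plane are written $p=(y,s)$ and $q=(x,t)$. We write $p\prec q$ if $s<t$, denote the set of such pairs by $\R^4_\uparrow$, and put $\dd(p;q)=-(x-y)^2/(t-s)$. We set $Q=\R\times(0,\infty)$ and $h_\e(\cdot,0)=f$.

For locally Lipschitz $u$, let
\[
\gamma_u=-\partial_tu+\tfrac14|\partial_xu|^2,\qquad \EE(u;U)=\iint_U(\gamma_u)_+^{5/2}\dif x\dif t.
\]
The functional $\EE$ is convex in $u$. The dilation $u^{\theta,\sigma}(x,t)=\theta u(x,\sigma+\theta t)$ satisfies
\begin{equation}\label{eq:dil}
\EE\big(u^{\theta,\sigma};\R\times[0,T]\big)=\theta^4\,\EE\big(u;\R\times[\sigma,\sigma+\theta T]\big).
\end{equation}
We write $u_\sigma=u*\rho_\sigma$, where $\rho_\sigma$ is a smooth probability density, even in each variable and supported in $[-\sigma/2,\sigma/2]^2$.

The upper and lower rates of a family of events are
\[
\RR^+(\mathsf A_\e)=\limsup_{\e\to0}\big(-\e^3\log\PP(\mathsf A_\e)\big),\qquad
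\RR^-(\mathsf A_\e)=\liminf_{\e\to0}\big(-\e^3\log\PP(\mathsf A_\e)\big).
\]
The lower rate of a finite union is the minimum of the lower rates. A \emph{ceiling event} is an event $\{\LL\le\phi\text{ on }\Gamma\}$, where $\Gamma\subset\R^4_\uparrow$ and $\phi:\Gamma\to\R$ are deterministic. Since $\LL$ is continuous, it is a decreasing limit of ceiling events with $\Gamma$ finite.

\subsection{Assumptions and quoted results}

The data satisfy the following hypotheses.
\begin{itemize}
\item[(H1)] (Initial condition) The map $f:\R\to[-\infty,\infty)$ is upper semicontinuous and bounded above, and $f(y_0)>-\infty$ for some $y_0$.
\item[(H2)] (Ceiling, in Sections \ref{sec:duality} and \ref{sec:tails}) The set $K\subset Q$ is compact and nonempty, $T$ is its largest time coordinate, and $g:K\to\R$ is continuous.
\end{itemize}
Subtracting a constant from $f$ and $g$, we may assume $f\le0$ when convenient. We use the following known facts.
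\begin{itemize}
\item[(L1)] (Basic properties, \cite[Section 10]{DOV}) The function $\LL$ is continuous on $\R^4_\uparrow$, and for $s<r<t$,
\[
\LL(y,s;x,t)=\max_z\big\{\LL(y,s;z,r)+\LL(z,r;x,t)\big\}.
\]
The fields $\LL(\cdot,s_i;\cdot,t_i)$ are independent if the intervals $(s_i,t_i)$ are disjoint. The law of $\LL-\dd$ is invariant under translations of the plane and under the shears $(x,t)\mapsto(x+bt,t)$. For $b>0$, the field $b\,\LL(b^{-2}y,b^{-3}s;b^{-2}x,b^{-3}t)$ has the law of $\LL$.

\item[(L2)] (One-point law, \cite{DOV,RRV}) The variable $(\LL_\e-\dd)(p;q)$ has the law of $\e(t-s)^{1/3}\chi$, where $\chi$ is GUE Tracy-Widom. As $r\to\infty$, we have $\log\PP(\chi\le-r)\sim-r^3/12$ and $\log\PP(\chi\ge r)\sim-\frac43r^{3/2}$.

\item[(L3)] (Global bound, from \cite[Corollary 10.7]{DOV}) For each $T$ there is a random variable $Z$ with $\PP(Z>z)\le Ce^{-z^{3/2}/C}$ such that $|\LL-\dd|(p;q)\le Z(1+|x|+|y|)^{1/2}$ whenever $-T\le s<t\le T$.

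\item[(L4)] (Brownian last passage percolation, \cite[Theorem 1.5]{DOV}) Let $(B_j)_{j\in\mathbb Z}$ be independent two-sided Brownian motions, and put $[q]_n=(t+2xn^{-1/3},\lfloor tn\rfloor)$. A path from $[p]_n=(a,k)$ to $[q]_n=(b,l)$ is a set $\bigcup_{j=k}^l[a_{j-1},a_j]\times\{j\}$ with $a=a_{k-1}\le\dots\le a_l=b$. Its weight is
\[
n^{1/6}\sum_{j=k}^l\big(B_j(a_j)-B_j(a_{j-1})\big)-2(t-s)n^{2/3}-2(x-y)n^{1/3}.
\]
Let $\LL^n(p;q)$ be the maximal weight. In a suitable coupling, $\LL^n\to\LL$ in probability, uniformly on compact subsets of $\R^4_\uparrow$.

\item[(L5)] (Upper deviations, a special case of the main theorem of \cite{DDV}) Let $\mu$ be a finite sum of positive multiples of the length measures on disjoint segments $\{x_j\}\times[s_j,t_j]$. Put $e_\mu(p;q)=\sup_X\{\mu(\operatorname{graph}X)-\int\dot X^2\}$, the supremum being over $H^1$ curves from $p$ to $q$. Then for compact $\Gamma\subset\R^4_\uparrow$ and $\delta>0$,
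\[
\liminf_{\e\to0}\ \e^{3/2}\log\PP\big(|\LL_\e-e_\mu|<\delta\text{ on }\Gamma\big)>-\infty.
\]
\end{itemize}
Fact (L5) is used only in Section \ref{sec:ldp}. By (L1), $h_\e(q)\ge h_\e(p)+\LL_\e(p;q)$. By (L3), $h_\e$ is continuous on $Q$, $\LL_\e\to\dd$ locally uniformly, and the ceiling event
\[
\mathsf G_\e=\big\{\LL_\e(p;q)\le\dd(p;q)+\sqrt\e\,(1+|x|+|y|)\text{ whenever }0\le s<t\le T\big\}
\]
has probability tending to $1$.

\section{Two problems in duality}\label{sec:duality}

Let $Q_W=[-W,W]\times[0,T]$ contain $K$. Let $\mathcal K_0$ be the set of $u\in C^1(Q_W)$ such that $u(\cdot,0)\ge f$ on $[-W,W]$ and $u\le g$ on $K$. The first problem is
\begin{equation}\label{eq:primal}
V_W(g)=\inf_{u\in\mathcal K_0}\EE(u;Q_W).
\end{equation}
Let $\mathcal K_1$ consist of the quadruples $(m,w,\mu,\nu)$ such that $m,w\in L^1(Q_W)$, $m\ge0$, $\mu$ and $\nu$ are finite nonnegative measures on $[-W,W]$ and $K$, and
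\begin{equation}\label{eq:cont}
\iint_{Q_W}(m\,\partial_tu+w\,\partial_xu)=\int u\dif\nu-\int u(\cdot,0)\dif\mu\qquad\forall u\in C^1(Q_W).
\end{equation}
The second problem is to minimize over $\mathcal K_1$ the functional
\[
\mathcal B=\iint_{Q_W}\Big(\frac{w^2}{m}+\frac35\Big(\frac{\pi^2}{12}\Big)^{1/3}m^{5/3}\Big)\dif x\dif t+\int g\dif\nu-\int f\dif\mu.
\]
Where $m=0$, the quotient $w^2/m$ is $0$ if $w=0$ and $+\infty$ otherwise.

\begin{lemma}\label{lem:duality}
The map $\delta\mapsto V_W(g+\delta)$ is finite and continuous on $\R$, and
\[
c_*V_W(g)=-\min_{\mathcal K_1}\mathcal B.
\]
\end{lemma}

\begin{proof}
For any $g$, a suitable function $u_0=C_1-C_2t$ satisfies both constraints with a positive margin. The map is therefore finite. It is convex, hence continuous.

For the identity we argue as in \cite[Section 2]{GMP}. Define $\Lambda u=(\partial_tu,\partial_xu,u(\cdot,0),u|_K)$, with values in $C(Q_W)^2\times C([-W,W])\times C(K)$. On this space let
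\[
\mathcal G(a,b,k,l)=c_*\iint_{Q_W}(b^2/4-a)_+^{5/2}\quad\text{if }k\ge f\text{ and }l\le g,
\]
and $\mathcal G=+\infty$ otherwise. The functional $\mathcal G$ is convex, and continuous at $\Lambda u_0$. By the Fenchel-Rockafellar theorem,
\[
c_*V_W(g)=-\min\{\mathcal G^*(\zeta):\Lambda^*\zeta=0\}.
\]
For $\zeta=(-m,-w,-\mu,\nu)$, the constraint is \eqref{eq:cont}. For real $m\ge0$ and $w$, the substitution $\gamma=b^2/4-a$ gives
\[
\sup_{a,b}\big\{-am-bw-c_*(b^2/4-a)_+^{5/2}\big\}=\frac{w^2}m+\frac35\Big(\frac2{5c_*}\Big)^{2/3}m^{5/3},
\]
and the supremum is infinite if $m<0$. Note that $(2/(5c_*))^2=\pi^2/12$. The integrand of $\mathcal G$ is finite and continuous, so its integral has a finite conjugate only at absolutely continuous measures, where the conjugate is computed pointwise \cite{R}. The last two variables force $\mu,\nu\ge0$ and contribute $\int g\dif\nu-\int f\dif\mu$, since $f$ is a decreasing limit of continuous functions. Hence $\mathcal G^*(\zeta)=\mathcal B$.
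\end{proof}

We now solve a family of examples. For $\alpha>0$, let $f_\alpha(y)=(1-\alpha^{-2})y^2$ if $|y|\le2\alpha$, and $f_\alpha(y)=-\infty$ otherwise. Let $f_0$ be the narrow wedge, equal to $0$ at the origin and to $-\infty$ elsewhere.

\begin{lemma}\label{lem:explicit}
Let $f=f_\alpha$ with $\alpha\ge0$, $K=\{(0,1)\}$ and $g=-1$. For all large $W$,
\[
V_W(g)=\frac{5\pi(1+\alpha)}{48\sqrt3}=\frac{1+\alpha}{12\,c_*}.
\]
\end{lemma}

\begin{proof}
Put $\Pi(z)=\alpha(1-z)^2+2z(1-z)$ and $N=\int_0^1\Pi=(1+\alpha)/3$. Define $z:[0,1]\to[0,1]$ by $\int_0^{z(t)}\Pi=Nt$, and set $R(t)=(3N)^{-1/2}\Pi(z(t))^{3/2}$. Using $\dot z=N/\Pi$ and $(\Pi')^2-2\Pi\Pi''=4$, we find on $(0,1)$
\[
R\dot R=\tfrac12\Pi\Pi',\qquad \dot R^2=\tfrac34(\Pi')^2\dot z,\qquad R\ddot R=-\dot z,\qquad \dot z^{3/2}R=N/\sqrt3.
\]
Let $\bar u(x,t)=-x^2\dot R/R-z(t)$. Then $\gamma_{\bar u}=\dot z\,(1-x^2/R^2)$. Since $\int_{-1}^1(1-\xi^2)^{5/2}\dif\xi=5\pi/16$,
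\[
\EE\big(\bar u;\R\times(0,1)\big)=\frac{5\pi}{16}\int_0^1\dot z^{5/2}R\dif t=\frac{5\pi N}{16\sqrt3},
\]
which is the claimed value.

We have $\bar u(0,t)=-z(t)$. If $\alpha>0$, then $\bar u$ is smooth up to $t=0$ and $\bar u(y,0)=(1-\alpha^{-2})y^2$. Thus in all cases $\bar u^{\theta,(1-\theta)/2}$ satisfies the constraints of $\mathcal K_0$ up to errors that vanish as $\theta\uparrow1$. After adding a small constant, \eqref{eq:dil} and the continuity in Lemma \ref{lem:duality} give $V_W(g)\le\EE(\bar u;\R\times(0,1))$.

Conversely, let $W>\max R$ and $u\in\mathcal K_0$. Along the curve $X=\xi R$, with $|\xi|\le1$,
\[
-\frac{\mathrm d}{\mathrm dt}u(X,t)=\gamma_u+\dot X^2-\big(\dot X+\tfrac12\partial_xu\big)^2.
\]
The same identity holds for $\bar u$, and then the square vanishes. Moreover $R(0)\le\alpha$, $X(1)=0$, and $\bar u(X,t)=-\xi^2R\dot R-z$ has the limits $f_\alpha(X(0))$ and $-1$ at $t=0$ and $t=1$. Since $\dot R^2$ is integrable, it follows that
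\[
\int_0^1(\gamma_u-\gamma_{\bar u})(\xi R(t),t)\dif t\ge0.
\]
Multiply by $(1-\xi^2)^{3/2}$ and integrate in $\xi$. As $\dot z^{3/2}R$ is constant, we get $\iint(\gamma_{\bar u})_+^{3/2}(\gamma_u-\gamma_{\bar u})\ge0$. Convexity of $a\mapsto a_+^{5/2}$ now gives $\EE(u;Q_W)\ge\EE(\bar u;\R\times(0,1))$.
\end{proof}

The pair $(\bar u,\frac52c_*(\gamma_{\bar u})_+^{3/2})$ solves \eqref{eq:mfg} where the density is positive. The case $\alpha=0$ also gives an estimate for every $u\in C^1(\R\times[s,s+\tau])$:
\begin{equation}\label{eq:holder}
u(y,s)-u(y,s+\tau)\le\big(12\,c_*\,\tau\,\EE(u;\R\times[s,s+\tau])\big)^{1/3}.
\end{equation}
Indeed, if the left side equals $r>0$, then $r^{-1}\big(u(y+\sqrt{r\tau}\,x,s+\tau t)-u(y,s)\big)$ is a competitor, and this change of variables multiplies $\EE$ by $\tau r^{-3}$.

\section{The cost of a subsolution of the HJ equation}\label{sec:cost}

In this section we find a constant $c\in[0,\infty)$ for which the relaxed event associated with a smooth function $u$ has rate $c\,\EE(u)$ (Proposition \ref{prop:slab}). We then extend one of the two bounds to rough functions (Proposition \ref{prop:relax}).

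\subsection{Estimates on the directed landscape}

\begin{lemma}\label{lem:fkg}
\begin{itemize}
\item[(i)] Ceiling events satisfy $\PP(\bigcap_{i=1}^k\mathsf A_i)\ge\prod_{i=1}^k\PP(\mathsf A_i)$.
\item[(ii)] For finite $\Gamma$, the map $\phi\mapsto\PP(\LL\le\phi\text{ on }\Gamma)$ is log-concave on $\R^\Gamma$.
\end{itemize}
\end{lemma}

\begin{proof}
The weights of finitely many paths in (L4) are affine functions, with nonnegative coefficients, of finitely many independent Gaussian increments. An event that bounds these weights from above is decreasing in the increments, and is a convex set jointly in the increments and the bounds. For such events, (i) is Harris's inequality and (ii) is the log-concavity of Gaussian measures \cite{P}. Both pass to countable families of paths by monotone convergence, and to arbitrary families by continuity of the $B_j$. In particular they hold for $\LL^n$.

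Let $\mathsf A$ be a ceiling event with finitely many constraints. Let $\mathsf A_\delta$ be obtained by raising the bounds by $\delta>0$, and let $\mathsf A^n_\delta$ be the same event for $\LL^n$. By (L4),
\begin{equation}\label{eq:limit}
\PP(\mathsf A)\le\liminf_n\PP(\mathsf A^n_\delta)\le\limsup_n\PP(\mathsf A^n_\delta)\le\PP(\mathsf A_{2\delta}).
\end{equation}
Since $\PP(\mathsf A_{2\delta})\downarrow\PP(\mathsf A)$ as $\delta\downarrow0$, both statements pass to $\LL$. Another monotone limit gives (i) for arbitrary ceiling events.
\end{proof}

For a square $S=[x,x+\eta]\times[t,t+\eta]$, put $S^-=(x,t-\eta)$ and $S^+=(x,t+2\eta)$. Call $S$ \emph{$\delta$-bad} if $\min\{\LL_\e(S^-;q),\LL_\e(q;S^+)\}<-\eta-\delta$ for some $q\in S$.

\begin{lemma}\label{lem:square}
There is a universal $c_0>0$ such that $\RR^-(S\text{ is $\delta$-bad})\ge c_0\delta^3/\eta$.
\end{lemma}

\begin{proof}
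Let $S_k$ be a dyadic subsquare of side $2^{-k}\eta$, with parent $S_{k-1}$. The pair $(S_{k-1}^-;S_k^-)$ has duration $2^{-k}\eta$ or $2^{1-k}\eta$, and displacement at most $2^{-k}\eta$. By (L2), for large $r$ the inequalities
\[
\LL_\e(S_{k-1}^-;S_k^-)\ge-2^{-k}\eta-\e(2^{1-k}\eta)^{1/3}2^{k/6}r
\]
hold for all subsquares outside an event of probability at most $\sum_{k\ge1}4^ke^{-2^{k/2}r^3/13}\le e^{-r^3/13}$. Sum them along a sequence of squares shrinking to $q$. By (L1), we obtain $\LL_\e(S^-;q)\ge-\eta-C\e\eta^{1/3}r$. The pairs $(S_k^+;S_{k-1}^+)$ bound $\LL_\e(q;S^+)$ in the same way. Now take $r=\delta/(C\e\eta^{1/3})$.
\end{proof}

\subsection{The cell problem}

Fix $0\le s<t$, $\tau=t-s$, and constants $A,M\ge1$. For a compact interval $J$, a slope $|P|\le A$ and a toll $0<a\le A$, define
\[
\mathsf B_\e(J,P,a)=\big\{\LL_\e(y,s;x,t)\le P(x-y)+(P^2/4-a)\tau\ \text{ for all }x\in J,\ y\in\R\big\}.
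\]
Let $\mathsf B'_\e(J,P,a)$ be the larger event in which only the pairs with $|x-y|\le4A\tau$ are constrained.

We need distant blocks to be nearly independent. An additive error of size $e^{-C\e^{-3/2}}$ would be too large at our speed, so we prove a multiplicative bound.

\begin{lemma}\label{lem:decouple}
There is $\e_0=\e_0(A,M,\tau)>0$ such that the following holds for $\e<\e_0$. If $J_1,\dots,J_k$ have length $M\tau$ and mutual distances at least $32A\tau$, then
\[
\PP\Big(\bigcap_i\mathsf B'_\e(J_i,P_i,a_i)\Big)\le\prod_i4\,\PP\big(\mathsf B_\e(J_i,P_i,a_i)\big).
\]
\end{lemma}

\begin{proof}
Write $\mathsf B_i$ and $\mathsf B_i'$ for the events. If $|x-y|>4A\tau$, the bound in $\mathsf B_i$ exceeds $\dd$ by at least $2A|x-y|$. By (L3) and translation invariance, these constraints hold with probability at least $1/2$ for small $\e$. Lemma \ref{lem:fkg} gives $\PP(\mathsf B'_i)\le2\PP(\mathsf B_i)$.

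It remains to prove $\PP(\bigcap\mathsf B_i')\le\prod2\PP(\mathsf B_i')$. It suffices to do so, with a uniform $\e_0$, when only finitely many constraints are kept in each event. We use the model (L4), rescaled as in \eqref{eq:h}, and keep the notation $[q]_n$ for the rescaled embedding. Let $\mathsf C_i$ be the event $\mathsf B_i'$ for $\LL^n_\e$, with bounds raised by $\delta$. Let
\[
U_i=\big\{[(\xi,r)]_n:\ \operatorname{dist}(\xi,J_i)\le12A\tau,\ s\le r\le t\big\}.
\]
For large $n$ the sets $U_i$ are disjoint. Let $\mathsf C_i^{\rm loc}\supset\mathsf C_i$ be the event obtained by constraining only the paths contained in $U_i$. These events are independent. Let $\mathsf O_i$ be the event that every path which joins a constrained pair and leaves $U_i$ has weight at most $-5A^2\tau$. All the bounds in $\mathsf C_i$ are at least $-5A^2\tau$, so $\mathsf C_i^{\rm loc}\cap\mathsf O_i\subset\mathsf C_i$.

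In the coordinates $(\xi,r)$, the jumps of a path tend to zero as $n\to\infty$. A path from $p$ to $q$ that leaves $U_i$ therefore contains a point $[z]_n$, where $z=(\xi,r)$, $s\le r\le t$ and $8A\tau\le\operatorname{dist}(\xi,J_i)\le12A\tau$. Put $p^-=p-(0,\tau)$ and $q^+=q+(0,\tau)$. Weights add under concatenation, so the weight of the path is at most
\[
\LL^n_\e(p^-;z)-\LL^n_\e(p^-;p)+\LL^n_\e(z;q^+)-\LL^n_\e(q;q^+).
\]
These four pairs range over a compact subset of $\R^4_\uparrow$. As $n\to\infty$ and then $\e\to0$, the expression converges uniformly, in probability, to $\dd(p^-;z)+\dd(z;q^+)\le-32A^2\tau$. Hence $\PP(\mathsf O_i)\ge1/2$ for $\e<\e_0$ and large $n$. By translation invariance of $\LL$, the threshold $\e_0$ does not depend on the position of $J_i$.

Harris's inequality for path weights gives $\PP(\mathsf C_i^{\rm loc})\le2\PP(\mathsf C_i)$. Thus
\[
\PP\Big(\bigcap_i\mathsf C_i\Big)\le\prod_i\PP(\mathsf C_i^{\rm loc})\le\prod_i2\,\PP(\mathsf C_i).
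\]
Let $n\to\infty$ and $\delta\to0$, using \eqref{eq:limit}.
\end{proof}

For $\ell,r>0$, set
\[
\Psi(\ell,r)=-\log\PP\big(\LL(y,0;x,1)\le-r\ \text{ for all }x\in[0,\ell],\ y\in\R\big).
\]

\begin{lemma}\label{lem:cell}
The limits
\[
\kappa(r)=\lim_{\ell\to\infty}\frac{\Psi(\ell,r)}\ell=\inf_{\ell>0}\frac{\Psi(\ell,r)}\ell,\qquad
c=\lim_{r\to\infty}\frac{\kappa(r)}{r^{5/2}}=\inf_{r>0}\frac{\kappa(r)}{r^{5/2}}
\]
exist and are finite. If $|J|=M\tau$, then $\mathsf B_\e=\mathsf B_\e(J,P,a)$ satisfies
\begin{equation}\label{eq:block}
cM\tau^2a^{5/2}\le\RR^-(\mathsf B_\e)\le\RR^+(\mathsf B_\e)\le c(M+32A)\tau^2a^{5/2}.
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1 [Subadditivity in space].} By (L2) and continuity, each $(y,x)$ has a neighborhood on which $\LL(\cdot,0;\cdot,1)\le-r$ with positive probability. By (L3), the same is true of the region $x\in[0,\ell]$, $|y|\ge R$, for large $R$. Compactness and Lemma \ref{lem:fkg} give $\Psi<\infty$. By the same lemma $\Psi$ is subadditive in $\ell$. It is also nondecreasing, so the first limit exists and equals the infimum.

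\textbf{Step 2 [Subadditivity in time].} Fix an integer $n\ge1$. Choose $z$ so that, with probability at least $1/2$, we have $\LL\le\dd+z(1+|x|+|y|)^{1/2}$ for times in $[0,n]$. Suppose that this event occurs, and that
\[
\LL(y,i-1;x,i)\le-r\qquad\text{for }1\le i\le n,\quad y\in\R,\quad x\in[-\sqrt\ell,\ell+\sqrt\ell].
\]
Take $x_0,\dots,x_n$ with $x_n\in[0,\ell]$, and put $\Delta=\max_i|x_i-x_n|$. If $\Delta\le\sqrt\ell$, then $\sum_i\LL(x_{i-1},i-1;x_i,i)\le-nr$. Otherwise the sum is at most $-\Delta^2/n+nz(1+2\ell+2\Delta)^{1/2}$, which is below $-nr$ when $\ell$ is large. Hence $\LL(x_0,0;x_n,n)\le-nr$. By scaling and Lemma \ref{lem:fkg},
\[
\Psi(n^{-2/3}\ell,n^{2/3}r)\le n\,\Psi(\ell+2\sqrt\ell,r)+\log2.
\]
Letting $\ell\to\infty$ gives $\kappa(n^{2/3}r)\le n^{5/3}\kappa(r)$. As $\kappa$ is nondecreasing, it follows that
\[
\limsup_{r'\to\infty}\frac{\kappa(r')}{(r')^{5/2}}\le\frac{\kappa(r)}{r^{5/2}}\qquad\text{for every }r>0.
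\]
This proves the claim about $c$.

\textbf{Step 3 [Blocks].} The constraint in $\mathsf B_\e$ can be written $\LL_\e-\dd\le(x-y+P\tau/2)^2/\tau-a\tau$. By shear invariance its probability does not depend on $P$. By scaling, for any interval $J$,
\[
-\log\PP(\mathsf B_\e)=\Psi(\ell,r),\qquad \ell=|J|\tau^{-2/3}\e^{-1/2},\qquad r=a\tau^{2/3}\e^{-1}.
\]
Since $\ell r^{5/2}=|J|\tau a^{5/2}\e^{-3}$, the first inequality in \eqref{eq:block} follows.

An interval of length $k(M+32A)\tau$ contains $k$ intervals as in Lemma \ref{lem:decouple}. With $\ell'=(1+32A/M)\ell$, that lemma gives $\Psi(k\ell',r)\ge k(\Psi(\ell,r)-\log4)$. Letting $k\to\infty$, we get $\Psi(\ell,r)\le\ell'\kappa(r)+\log4$. Letting $\e\to0$ gives the last inequality.
\end{proof}

\subsection{Smooth subsolutions}

Fix $T>0$. For a function $u$, define
\[
\mathsf E_\e(u;s,t)=\big\{\LL_\e(y,s;x,t)\le u(x,t)-u(y,s)\ \text{ for all }x,y\in\R\big\}.
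\]
Let $\mathsf E^W_\e(u;s,t)$ be the same event with $x,y\in[-W,W]$. On $\mathsf E_\e(u;s,t)$, the inequality $h_\e(\cdot,s)\le u(\cdot,s)$ implies $h_\e(\cdot,t)\le u(\cdot,t)$.

Call $u\in C^\infty(\R\times[0,T])$ \emph{tame} if $u=(1+t)|x|+k_1t+k_2$ for large $|x|$, with constants $k_1,k_2$. For such $u$ we fix $A\ge1$ with $|\partial_xu|\le A$, $\partial_tu\ge|x|-A$ and $\gamma_u\le A-1$. By Young's inequality, with $\tau=t-s$,
\begin{equation}\label{eq:margin}
u(q)-u(p)-\dd(p;q)\ge\tau\big(|x|-2A^2\big)+\frac{(x-y)^2}{2\tau}.
\end{equation}
In particular there is $c_\tau>0$ such that
\begin{equation}\label{eq:far}
u(q)-u(p)-\dd(p;q)\ge c_\tau(1+|x|+|y|)\qquad\text{if }|x|\ge4A^2\text{ or }|x-y|\ge4A\tau.
\end{equation}

\begin{proposition}\label{prop:slab}
Let $\theta>0$. The following bounds hold for all sufficiently small $\tau=t-s$, uniformly in $s$.
\begin{itemize}
\item[(i)] If $u$ is tame and $[s,t]\subset[0,T]$, then
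\[
\RR^+\big(\mathsf E_\e(u;s,t)\big)\le c\,\EE(u;\R\times[s,t])+\theta\tau.
\]
\item[(ii)] If $u$ is smooth near $[-W,W]\times[T_1,T_2]$ and $[s,t]\subset[T_1,T_2]$, then
\[
\RR^-\big(\mathsf E^W_\e(u;s,t)\big)\ge c\,\EE(u;[-W,W]\times[s,t])-\theta\tau.
\]
\end{itemize}
\end{proposition}

\begin{proof}
In case (ii), let $A\ge1$ bound $|\partial_xu|$ and $\gamma_u+1$ on the rectangle. Fix $M\ge1$ and $\beta\in(0,1)$. For an interval $J_i$ of length $M\tau$ and center $x_i$, put $P_i=\partial_xu(x_i,s)$ and $a_i=\gamma_u(x_i,s)$. If $x\in J_i$, $|x-y|\le4A\tau$ and $\tau$ is small, Taylor's formula gives
\begin{equation}\label{eq:taylor}
\big|u(x,t)-u(y,s)-P_i(x-y)-(P_i^2/4-a_i)\tau\big|\le C_M\tau^2\le\beta\tau.
\end{equation}

(i) Cover $[-4A^2,4A^2]$ by adjacent intervals $J_i$. By \eqref{eq:far} and \eqref{eq:taylor}, for small $\e$,
\[
\mathsf E_\e(u;s,t)\supset\mathsf G_\e\cap\bigcap_i\mathsf B_\e\big(J_i,P_i,(a_i)_++\beta\big).
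\]
By Lemma \ref{lem:fkg} and \eqref{eq:block}, the upper rate is at most $c(M+32A)\tau^2\sum_i((a_i)_++\beta)^{5/2}$.

(ii) Divide $[-W,W]$ into cells of length $(M+32A)\tau$, discarding the remainder, and center one interval $J_i$ in each cell. By \eqref{eq:taylor},
\[
\mathsf E^W_\e(u;s,t)\subset\bigcap_{i:\,a_i>\beta}\mathsf B'_\e(J_i,P_i,a_i-\beta).
\]
By Lemma \ref{lem:decouple} and \eqref{eq:block}, the lower rate is at least $cM\tau^2\sum_i(a_i-\beta)_+^{5/2}$.

After division by $\tau$, both bounds are Riemann sums of uniformly continuous functions, multiplied by $(1+32A/M)^{\pm1}$. It remains to choose $M$ large, $\beta$ small, and then $\tau$ small.
\end{proof}

The next lemma shows that tameness is no restriction.

\begin{lemma}\label{lem:tame}
Let $f\le0$, let $K\subset\R\times[0,T]$ be compact, and let $N\ge0$. There is $W_0=W_0(K,T,N)$ with the following property. If $W\ge W_0$, $\delta>0$, and $u\in C^1(Q_W)$ satisfies $u(\cdot,0)\ge f$ on $[-W,W]$, then there is a tame $v$ with $v(\cdot,0)\ge f$ on $\R$ and
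\[
\min(u,N)-\delta\le v\le\max(u,-N)+\delta\ \text{ on }K,\qquad \EE(v;\R\times[0,T])\le\EE(u;Q_W)+\delta.
\]
\end{lemma}

\begin{proof}
Approximating in $C^1$ and adding a small constant, we may assume that $u$ is a polynomial. Let
\[
\Phi_+=(1+t)|x|+(1+T)^2t+N,\qquad \Phi_-=(2+T)|x|+(2+T)^2t-N',
\]
with $N'$ so large that $\Phi_-\le-N$ on $K$. Both functions satisfy $\gamma_{\Phi_\pm}\le0$ a.e.\ in $\R\times[0,T]$. Choose $W_0\ge2$ so that $K\subset Q_{W_0}$, and $\Phi_-\ge\Phi_+$ for $|x|\ge W_0-1$ and $-\frac12\le t\le T+\frac12$.

The function $v_0=\min(\Phi_+,\max(u,\Phi_-))$ equals $\Phi_+$ in that region. Its gradient agrees a.e.\ with that of $u$, $\Phi_+$ or $\Phi_-$. Thus $v_0$ satisfies all the required inequalities with $\delta=0$. Its mollifications equal $\Phi_+$ for $|x|\ge W_0$ and converge uniformly. Their gradients converge boundedly and a.e.\ on $Q_W$. A fine mollification, plus a small constant, is the required $v$.
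\end{proof}

\subsection{The relaxed problem}

\begin{definition}
Let $0\le\lambda<\infty$. A function $u:Q\to[-\infty,\infty]$ is \emph{$\lambda$-reachable} if
\[
\RR^-\big(h_\e(q_i)\in O_i\text{ for }i=1,\dots,k\big)\le\lambda
\]
for all points $q_1,\dots,q_k\in Q$ and all open neighborhoods $O_i$ of $u(q_i)$ in $[-\infty,\infty]$.
\end{definition}

\begin{proposition}\label{prop:relax}
Let $u$ be $\lambda$-reachable, and set $u(\cdot,0)=f$.
\begin{itemize}
\item[(i)] For $0\le s<t$, we have $u(q)\ge u(p)+\dd(p;q)-(12\lambda(t-s))^{1/3}$.
\item[(ii)] If $u$ is locally bounded on $\R\times(0,T)$, where $T\le\infty$, then
\[
c\,\EE(u_\sigma;U_\sigma)\le\lambda,\qquad U_\sigma=\R\times(\sigma/2,T-\sigma/2).
\]
\end{itemize}
\end{proposition}

\begin{proof}
\textbf{Step 1 [Proof of (i)].} If (i) fails, there are real numbers $a<u(p)$ and $b>u(q)$ such that $r=\dd(p;q)+a-b$ exceeds $(12\lambda(t-s))^{1/3}$. The event $\{h_\e(p)>a,\ h_\e(q)<b\}$ forces $(\LL_\e-\dd)(p;q)\le-r$. By (L2) its lower rate is at least $r^3/(12(t-s))>\lambda$, a contradiction.

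\textbf{Step 2 [Mollification does not increase the rate].} By (i), the upper and lower semicontinuous envelopes of $u$ satisfy $u^*(x,t)\le u_*(x,t+\eta)+(12\lambda\eta)^{1/3}$. Integrating over compact rectangles and letting $\eta\to0$ gives $u^*=u_*$ a.e.\ in $\R\times(0,T)$. So $u$ is locally Riemann integrable there. Consequently $u_\sigma$ is a pointwise limit on $U_\sigma$ of finite convex combinations $\bar u=\sum_j\theta_ju(\cdot-z_j)$, with $z_j\in[-\sigma/2,\sigma/2]^2$.

For a finite set $\Sigma$, let
\[
\mathsf A_\e(\Sigma,u,\delta)=\big\{\LL_\e(p;q)\le u(q)-u(p)+\delta\ \text{ for all }p\prec q\text{ in }\Sigma\big\}.
\]
This event contains $\{|h_\e-u|<\delta/2\text{ on }\Sigma\}$, so its lower rate is at most $\lambda$ when $\Sigma\subset\R\times(0,T)$. For $\Sigma\subset U_\sigma$, Lemma \ref{lem:fkg}(ii) and translation invariance give
\[
\PP\big(\mathsf A_\e(\Sigma,\bar u,\delta)\big)\ge\prod_j\PP\big(\mathsf A_\e(\Sigma-z_j,u,\delta)\big)^{\theta_j}\ge\PP\Big(\mathsf A_\e\Big(\bigcup_j(\Sigma-z_j),u,\delta\Big)\Big).
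\]
We may take $\bar u$ arbitrarily close to $u_\sigma$ on $\Sigma$. Hence
\begin{equation}\label{eq:moll}
\RR^-\big(\mathsf A_\e(\Sigma,u_\sigma,\delta)\big)\le\lambda\qquad\text{for all finite }\Sigma\subset U_\sigma\text{ and }\delta>0.
\end{equation}

\textbf{Step 3 [Conclusion].} Fix a rectangle $U=[-W,W]\times[T_1,T_2]\subset U_\sigma$ and $\theta>0$, and put $v=u_\sigma+\theta t$. Divide $[T_1,T_2]$ by times $t_i$ into steps of equal length $\tau$, small enough for Proposition \ref{prop:slab}(ii) to apply to $v$. Put $\delta=\theta\tau/6$. Cover $U$ by finitely many squares $S$ of small side $\eta$, and let $\Sigma$ consist of the points $S^\pm$.

Suppose that $\mathsf A_\e(\Sigma,u_\sigma,\delta)$ occurs and that no square is $\delta$-bad. For $p\in S$ and $q\in\tilde S$ with $p\prec q$, (L1) gives
\[
\LL_\e(p;q)\le\LL_\e(S^-;\tilde S^+)+2\eta+2\delta\le u_\sigma(q)-u_\sigma(p)+C\eta+3\delta.
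\]
If $C\eta\le3\delta$, all the events $\mathsf E^W_\e(v;t_{i-1},t_i)$ therefore occur. They are independent. By \eqref{eq:moll}, Proposition \ref{prop:slab}(ii) and Lemma \ref{lem:square},
\[
\lambda\ge\min\big\{c\,\EE(v;U)-\theta(T_2-T_1),\ c_0\delta^3/\eta\big\}.
\]
Let $\eta\to0$, then $\theta\to0$, and finally let $U$ increase to $U_\sigma$.
\end{proof}

\section{Lower tails and the value of the constant}\label{sec:tails}

We can now compute the lower tails. Taking $K$ finite in the next theorem gives the joint lower tail at any finite collection of points and times.

\begin{theorem}\label{thm:tail}
The constant of Lemma \ref{lem:cell} is $c=c_*=\frac{4\sqrt3}{5\pi}$. Under (H1) and (H2), for all sufficiently large $W$,
\[
\lim_{\e\to0}\ \e^3\log\PP\big(h_\e\le g\text{ on }K\big)=-c_*V_W(g)=\min_{\mathcal K_1}\mathcal B.
\]
\end{theorem}

\begin{corollary}\label{cor:airy}
\begin{itemize}
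\item[(i)] Let $\mathcal A$ be the stationary Airy$_2$ process. For every $\beta>0$,
\[
\lim_{r\to\infty}\frac1{r^3}\log\PP\Big(\sup_{y\in\R}\big(\mathcal A(y)-\beta y^2\big)\le-r\Big)=-\frac1{12}\Big(1+\frac1{\sqrt\beta}\Big).
\]
\item[(ii)] The KPZ fixed point at time $1$, started from $0$, stays below $-r$ on $[0,\ell]$ with probability at most $\exp(-c_*\ell r^{5/2})$, for all $\ell,r>0$. Its persistence exponent satisfies $\kappa(r)\sim c_*r^{5/2}$ as $r\to\infty$.
\end{itemize}
\end{corollary}

\begin{proof}[Proof of Theorem \ref{thm:tail}]
Assume $f\le0$ and put $\mathsf H_\e=\{h_\e\le g\text{ on }K\}$. Take $W\ge W_0$, where $W_0$ is given by Lemma \ref{lem:tame} with $N=\|g\|_\infty+1$.

\textbf{Step 1 [$\RR^+(\mathsf H_\e)\le cV_W(g)$].} Let $0<\delta<1/2$, and let $u$ be a competitor for $V_W(g-2\delta)$. Lemma \ref{lem:tame} gives a tame $v$ with $v(\cdot,0)\ge f$ and $v\le g-\delta$ on $K$. Divide $[0,T]$ by the times $t_i=i\tau$, and consider the event
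\[
\mathsf G_\e\cap\bigcap_i\mathsf E_\e(v;t_{i-1},t_i).
\]
On it, $h_\e(\cdot,t_i)\le v(\cdot,t_i)$ for all $i$. If $(x,t)\in K$ and $t_i<t\le t_{i+1}$, then
\[
h_\e(x,t)\le\sup_y\Big\{v(y,t_i)-\frac{(x-y)^2}\tau+\sqrt\e\,(1+|x|+|y|)\Big\}\le v(x,t)+C(\tau+\sqrt\e).
\]
So the event is contained in $\mathsf H_\e$ when $\tau$ and $\e$ are small. By Lemma \ref{lem:fkg} and Proposition \ref{prop:slab}(i),
\[
\RR^+(\mathsf H_\e)\le c\big(\EE(u;Q_W)+\delta\big)+\delta T.
\]
Minimize over $u$ and let $\delta\to0$, using the continuity in Lemma \ref{lem:duality}.

\textbf{Step 2 [$\RR^-(\mathsf H_\e)\ge cV_W(g)$].} Let $\lambda=\RR^-(\mathsf H_\e)$, which is finite by Step 1. The set of $u\in[-\infty,\infty]^Q$ with $u\le g$ on $K$ is compact in the product topology. It contains a $\lambda$-reachable function $u$. Otherwise it would be covered by finitely many basic open sets, each with lower rate greater than $\lambda$.

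Apply Proposition \ref{prop:relax}(i) with $p=(y_0,0)$, and then with $q\in K$ at time $T$. It shows that $u$ is locally bounded on $\R\times(0,T)$, so $c\,\EE(u_\sigma;U_\sigma)\le\lambda$.

Let $t_*>0$ be the smallest time in $K$. For small $\sigma$, put $\theta=1-2\sigma/t_*$. For $(x,t)\in K$, the lag $t-(\sigma+\theta t)$ lies between $\sigma$ and $2\sigma T/t_*$. By Proposition \ref{prop:relax}(i) again, there is $\omega=O(\sigma^{1/3})$ such that
\[
u_\sigma(y,\sigma)\ge f(y)-\omega\quad\text{for }y\in\R,\qquad u_\sigma(x,\sigma+\theta t)\le g(x,t)+\omega\quad\text{for }(x,t)\in K.
\]
Since $\theta f\ge f$, the function $(u_\sigma)^{\theta,\sigma}+\omega$ is a competitor for $V_W(g+\delta)$, where $\delta=2\omega+(1-\theta)\|g\|_\infty$. By \eqref{eq:dil}, $cV_W(g+\delta)\le\lambda$. Now let $\sigma\to0$.

\textbf{Step 3 [The constant].} We have shown that $\RR^\pm(\mathsf H_\e)=cV_W(g)$ for all data. For the data of Lemma \ref{lem:explicit} with $\alpha=0$, we have $\PP(\mathsf H_\e)=\PP(\chi\le-1/\e)$. By (L2) the rate is $1/12$, while $V_W(g)=1/(12c_*)$. Hence $c=c_*$. The last identity of the theorem is Lemma \ref{lem:duality}.
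\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:airy}]
We may take $\mathcal A(y)=\LL(y,0;0,1)+y^2$, see \cite{DOV}. Put $\e=1/r$ and $\alpha=\beta^{-1/2}$. The event in (i) is
\[
\big\{(1-\beta)y^2+\LL_\e(y,0;0,1)\le-1\text{ for all }y\big\}.
\]
The constraints with $|y|>2\alpha$ hold on $\mathsf G_\e$ for small $\e$. By Lemma \ref{lem:fkg}, dropping them does not change the rate. Theorem \ref{thm:tail} and Lemma \ref{lem:explicit} then give the rate $(1+\alpha)/12$. Part (ii) is Lemma \ref{lem:cell} with $c=c_*$.
\end{proof}

\begin{remark}
For $\beta=1$ the supremum in (i) is $2^{-2/3}$ times a GOE Tracy-Widom variable. The value $1/6$ agrees with the known GOE tail constant $1/24$, which was not used in the proof. Up to scaling, $\kappa$ is the persistence exponent of the Airy$_1$ process, studied in \cite{FL}.
\end{remark}

\section{The large deviation principle}\label{sec:ldp}

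We give $C(Q)$ the topology of locally uniform convergence. Let $\mathcal K$ be the set of pairs $(u,\gamma)\in C(Q)\times L^{5/2}(Q)$ such that $\gamma\ge0$, $\partial_xu\in L^2_{\rm loc}(Q)$, and
\[
-\partial_tu+\tfrac14|\partial_xu|^2\le\gamma\ \text{ in }\mathcal D'(Q),\qquad \liminf_{t\downarrow0}u(y,t)\ge f(y)\ \text{ for all }y\in\R.
\]
With the convention $\inf\emptyset=\infty$, define
\[
I_f(u)=\inf\Big\{c_*\iint_Q\gamma^{5/2}:\ (u,\gamma)\in\mathcal K\Big\}.
\]
If $u$ is locally Lipschitz and satisfies the initial inequality, then $I_f(u)=c_*\EE(u;Q)$, as in \eqref{eq:informal}.

\begin{theorem}\label{thm:ldp}
Assume (H1). For every open set $O\subset C(Q)$ and every compact set $F\subset C(Q)$,
\[
\liminf_{\e\to0}\e^3\log\PP(h_\e\in O)\ge-\inf_OI_f,\qquad
\limsup_{\e\to0}\e^3\log\PP(h_\e\in F)\le-\inf_FI_f.
\]
\end{theorem}

\begin{remark}
The family $h_\e$ is not exponentially tight at this speed: by (L2), the event $\{h_\e(0,1)\ge R\}$ has rate zero for every $R$. This is why the upper bound is stated for compact sets. The lower-tail events, which are not compact, are covered by Theorem \ref{thm:tail}.
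\end{remark}

The events $\mathsf E_\e$ keep $h_\e$ below a given profile. To keep it close to the profile, we raise it during short time intervals. The next lemma shows that this has negligible cost.

\begin{lemma}\label{lem:lift}
Let $v$ be tame, with constant $A$. Let $0\le s<t\le T$, $\eta=t-s$, $N>0$, and let $x_1,\dots,x_n$ be distinct. There are $C,\e_0>0$ such that the following holds for $\e<\e_0$ and every continuous $k\le v(\cdot,s)$ with $k(y_0)\ge-N$. With probability at least $\exp(-C\e^{-3/2})$, the function $k'(x)=\sup_y\{k(y)+\LL_\e(y,s;x,t)\}$ satisfies
\[
k'\le v(\cdot,t)+6A^2\eta\ \text{ on }\R,\qquad k'(x_j)\ge v(x_j,t)\ \text{ for all }j.
\]
\end{lemma}

\begin{proof}
\textbf{Step 1 [A deterministic metric].} Put $k_j=\sup_y\{k(y)-(x_j-y)^2/\eta\}$. By \eqref{eq:margin},
\begin{equation}\label{eq:free}
k(y)-\frac{(x-y)^2}{2\eta}\le v(x,t)+2A^2\eta\qquad\text{for all }x,y.
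\end{equation}
We can therefore choose positive integer multiples $b_j$ of $\eta$ such that
\[
v(x_j,t)+3A^2\eta\le k_j+b_j\le v(x_j,t)+4A^2\eta.
\]
Since $k(y_0)\ge-N$, only finitely many vectors $(b_j)$ arise. For the same reason, and since $k\le v(\cdot,s)$, the supremum defining $k_j$ may be restricted to $|y|\le R_0$, with $R_0$ independent of $k$.

Let $\mu$ put mass $b_j$ uniformly on $\{x_j\}\times[t-\eta',t]$, where $\eta'<\eta$ is small and independent of $k$. Following the $j$th segment gives $e_\mu(y,s;x_j,t)\ge b_j-(x_j-y)^2/(\eta-\eta')$. Hence, for small $\eta'$,
\begin{equation}\label{eq:liftlow}
\sup_{|y|\le R_0}\big\{k(y)+e_\mu(y,s;x_j,t)\big\}\ge k_j+b_j-\eta\ge v(x_j,t)+\eta.
\end{equation}

Now consider any curve $X$ from $(y,s)$ to $(x,t)$. If it meets only the $j$th segment, its value is at most $b_j-(x_j-y)^2/\eta-(x-x_j)^2/\eta$. If it meets two segments, then $\int\dot X^2\ge\min_{i\ne j}|x_i-x_j|^2/\eta'\ge2\sum_jb_j$ for small $\eta'$. In that case, and also if it meets no segment, its value is at most $-\frac12\int\dot X^2\le-(x-y)^2/(2\eta)$. Using \eqref{eq:free} and $|\partial_xv|\le A$, we obtain
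\begin{equation}\label{eq:liftup}
k(y)+e_\mu(y,s;x,t)\le v(x,t)+5A^2\eta\qquad\text{for all }x,y.
\end{equation}

\textbf{Step 2 [Probability].} Let $R\ge\max(R_0,|x_1|,\dots,|x_n|)$. By (L5), the event
\begin{equation}\label{eq:near}
|\LL_\e-e_\mu|(y,s;x,t)\le\eta\qquad\text{for }|x|,|y|\le R
\end{equation}
has probability at least $\exp(-C_1\e^{-3/2})$ for small $\e$. The constant $C_1$ can be taken independent of $R$. Indeed, the lower limit in (L5) is at least $-\frac43\sum_jb_j^{3/2}(\eta')^{-1/2}$ for every $\Gamma$ and $\delta$, this being minus the rate of $e_\mu$ in \cite{DDV}.

We also require
\begin{equation}\label{eq:outer}
\LL_\e(y,s;x,t)\le v(x,t)-v(y,s)\qquad\text{if }\max(|x|,|y|)>R.
\end{equation}
For large $R$, these pairs satisfy \eqref{eq:far}. By (L1), the field $(y,x)\mapsto(\LL-\dd)(y,s;x,t)$ is stationary on $\R^2$. We apply the tail bound of (L3) on each unit square, in the unscaled variables. The probability that \eqref{eq:outer} fails is then at most
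\[
\sum_{i\ge R/(2\sqrt\e)}Ci\exp\big(-(i/\sqrt\e)^{3/2}/C\big)\le\exp\big(-R^{3/2}\e^{-3/2}/C_2\big)
\]
for small $\e$, with $C_2$ independent of $R$. Choose $R$ with $R^{3/2}>2C_1C_2$. Then \eqref{eq:near} and \eqref{eq:outer} hold together with probability at least $\frac12\exp(-C_1\e^{-3/2})$. With \eqref{eq:liftlow} and \eqref{eq:liftup}, they imply the conclusion. The estimates are uniform in $k$, because only finitely many measures $\mu$ occur.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ldp}]
\textbf{Part 1 [Upper bound].} Suppose that $\lambda=\RR^-(h_\e\in F)$ is finite. By a finite covering argument, $F$ contains a $\lambda$-reachable function $u$. Proposition \ref{prop:relax}(i) gives the initial inequality, and (ii) gives $c_*\EE(u_\sigma;U_\sigma)\le\lambda$. For nonnegative $\zeta\in C_c^\infty(Q)$ and small $\sigma$,
\[
\iint u_\sigma\partial_t\zeta+\frac14\iint\zeta\,|\partial_xu_\sigma|^2\le\iint\zeta\,(\gamma_{u_\sigma})_+.
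\]
Hence $\partial_xu_\sigma$ is bounded in $L^2_{\rm loc}$ and converges weakly to $\partial_xu$. Along a subsequence, $(\gamma_{u_\sigma})_+\mathbf 1_{U_\sigma}$ converges weakly in $L^{5/2}(Q)$ to some $\gamma$. By weak lower semicontinuity, $(u,\gamma)\in\mathcal K$ and $I_f(u)\le\lambda$.

\textbf{Part 2 [Lower bound].} Assume $f\le0$. Let $(u,\gamma)\in\mathcal K$ and put $\lambda=c_*\iint\gamma^{5/2}$. Let $K\subset\R\times(0,T)$ be compact and let $0<\delta<1/4$. It suffices to prove
\begin{equation}\label{eq:goal}
\RR^+\big(|h_\e-u|\le5\delta\text{ on }K\big)\le\lambda+(c_*+T)\delta.
\end{equation}

By Jensen's inequality, $\gamma_{u_\sigma}\le\gamma*\rho_\sigma$, so $c_*\EE(u_\sigma;\R\times(\sigma/2,\infty))\le\lambda$. Apply \eqref{eq:holder} to $u_\sigma$, and let $\sigma\to0$ and then $s\to0$. This gives
\[
u(y,r)\ge f(y)-(12\lambda r)^{1/3}\qquad\text{for all }y\in\R,\ r>0.
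\]
Take $W=W_0$ from Lemma \ref{lem:tame}, with $N=\max_K|u|+1$. Choose $r$ small, and then $\sigma$ much smaller. The function $u_\sigma(x,t+r)+\delta$ is then at least $f$ on $[-W,W]\times\{0\}$, and within $2\delta$ of $u$ on $K$. The lemma yields a tame $v$ with
\[
v(\cdot,0)\ge f,\qquad |v-u|\le3\delta\ \text{ on }K,\qquad c_*\EE(v;\R\times[0,T])\le\lambda+c_*\delta.
\]

Divide $[0,T]$ by the times $t_i=i\tau$, with $\tau$ small, and put $\eta=\tau^2$. Let $\Xi$ consist of $y_0$ and the points of $\tau\mathbb Z\cap[-W-1,W+1]$. Let $\mathsf D_i$ be the event that, for all $1\le j\le i$,
\[
h_\e(\cdot,t_j)\le v(\cdot,t_j)+6A^2\eta j\ \text{ on }\R,\qquad h_\e(\cdot,t_j)\ge v(\cdot,t_j)\ \text{ on }\Xi.
\]
To pass from $\mathsf D_{i-1}$ to $\mathsf D_i$, we first impose
\[
\mathsf E_\e(v;t_{i-1},t_i-\eta)\cap\big\{\LL_\e(y_0,t_{i-1};y_0,t_i-\eta)\ge-1\big\},
\]
which is independent of the past. The first event has upper rate $O(\tau)$, and the complement of the second has lower rate at least $1/(12\tau)$. So for small $\tau$ the intersection satisfies the bound of Proposition \ref{prop:slab}(i), with $\theta=\delta$.

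On this event and $\mathsf D_{i-1}$, the function $k=h_\e(\cdot,t_i-\eta)$ is at most $v(\cdot,t_i-\eta)+6A^2\eta(i-1)$, and $k(y_0)$ has a deterministic lower bound. Conditionally on the past, we apply Lemma \ref{lem:lift} on $[t_i-\eta,t_i]$ to the tame function $v+6A^2\eta(i-1)$ and the points of $\Xi$. It gives $\mathsf D_i$ with conditional probability at least $\exp(-C\e^{-3/2})$. By induction,
\[
\RR^+(\mathsf D_{T/\tau})\le c_*\EE(v;\R\times[0,T])+\delta T\le\lambda+(c_*+T)\delta.
\]

Finally, consider the squares of the grid $\tau\mathbb Z^2$ that meet $K$. By Lemma \ref{lem:square}, the event that one of them is $\delta$-bad has lower rate at least $c_0\delta^3/\tau$. For small $\tau$, removing it from $\mathsf D_{T/\tau}$ does not affect the last estimate. On what remains, every $q\in K$ lies in a square $S$ with
\[
h_\e(S^-)-\tau-\delta\le h_\e(q)\le h_\e(S^+)+\tau+\delta.
\]
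For small $\tau$ the points $S^\pm$ belong to $\Xi\times\{t_1,\dots,T\}$, where $|h_\e-v|\le6A^2T\tau$. Hence $|h_\e-v|\le\delta+C\tau\le2\delta$ on $K$. This proves \eqref{eq:goal}.
\end{proof}

\end{document}
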